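\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide,hyperref}

\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\cC}{\mathcal C}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{Definition}[Proposition]{Definition}

\title[Periodic points of smooth maps of the sphere]{On the growth of periodic points for smooth maps of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a $C^\infty$ map of the two-sphere of degree $d$, with $|d|\ge2$, has at least $|d|^{n-o(n)}$ distinct points of period $n$. This settles Shub's growth rate problem for $C^\infty$ maps. We also prove the growth rate inequality for all $C^1$ branched coverings, and for $C^r$ maps up to a loss of order $1/r$ in the exponent.
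\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The \emph{Lefschetz formula} is the basic device for obtaining periodic points from topology. Since it counts them with indices, it does not tell how many there are. If $f\colon S^2\to S^2$ has degree $d$, the indices of the fixed points of $f^n$ add up to $1+d^n$. Yet $z\mapsto 2z^2/|z|$ has degree two and no periodic points besides $0$ and $\infty$. Shub and Sullivan \cite{SS74} proved that a $C^1$ map with $|d|\ge2$ has infinitely many periodic points. Shub asked whether differentiability also forces the \emph{growth rate inequality}
\begin{equation}\label{eq.growth}
\limsup_{n\to\infty}\frac1n\log\#\Fix(f^n)\ge\log|d|.
\end{equation}
The question goes back to \cite{S74,SS74}, and it was posed again, for maps of degree two of the sphere, in \cite{S06}.

The inequality holds for generic smooth maps, whose periodic points have index $\pm1$, and for rational maps. The other known cases require some invariant structure. Pugh and Shub \cite{PS14} treated $C^1$ maps of degree two preserving the latitudes; see \cite{Mi14,GMN18} for extensions and for maps preserving the longitudes. Topological criteria are given in \cite{HIPRVX19,IPRX20}, the second for branched coverings with a suitable completely invariant region. To our knowledge, no exponential lower bound was available for general $C^\infty$ maps, or even for real analytic ones. The entropy of a $C^1$ map is at least $\log|d|$ by \cite{MP77}, but Katok's passage from entropy to periodic points \cite{K80} fails for non-invertible maps, as the torus map $(x,y)\mapsto(2x,y+\alpha)$ with $\alpha$ irrational shows.

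Here we prove \eqref{eq.growth} for every $C^\infty$ map of the sphere (Theorem~\ref{th.main}) and for every $C^1$ branched covering (Theorem~\ref{th.tame}). We do not settle the question for arbitrary $C^1$ maps. For $C^r$ maps we lose a term of order $1/r$ in the exponent, as in Yomdin's theorem on the entropy conjecture \cite{Y87}; for that conjecture, a $C^1$ counterexample has recently been announced in \cite{O26}.

The proof has a formal resemblance to the work of Alves, Dias and Vilarinho \cite{ADV19} on the liftability of expanding stationary measures, which builds on \cite{ADL13}. They work with random perturbations of a fixed power of the map, and they show that returns are frequent without locating them. This is done by an inequality
\begin{equation}\label{eq.RSH}
\eta R+S\ge H,
\end{equation}
in which $R$ counts returns, $H$ is known beforehand to be large, and the error $S$ is controlled by the construction alone \cite[Lemma 5.3]{ADV19}. In their case $H$ counts hyperbolic times. We assume no expansion, so their estimates do not apply, and we prove a topological inequality of the same form. We write $f^n=\psi\circ G$ with $G=f^2$, and we lift $\psi$ to a surface on which the inverse branches of several independent random perturbations of $G$ are single-valued. This gives \eqref{eq.RSH} with $R=\#\Fix(f^n)$, $H=|\deg\psi|$, and with $\eta$ and $S$ depending only on $G$ (Proposition~\ref{pr.count}).

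The estimate on the lift is the inequality of Milnor and Wood \cite{M58,W71}, applied to the circle at infinity of a family of hyperbolic surfaces as in Morita \cite{Mo88}. Related arguments appear in the topological proof of Szpiro's inequality \cite{ABKP00} and, for three moving points, in the use of value distribution to find fixed points of entire functions \cite{R52}. The additional difficulty here is that $G$ may have folds, so that its inverse branches have signs and cancel in pairs. We overcome it by comparing the lifts built from three and from five perturbations. The constants $\eta$ and $S$ are then bounded by polynomial approximation, in the spirit of \cite{AM65,Y87}.

Section~\ref{s.setting} contains the precise statements. In Section~\ref{s.rot} we introduce rotation numbers for loops of configurations and prove the form of the Milnor--Wood inequality that we need. In Section~\ref{s.count} we construct the lift and obtain the counting inequality. In Section~\ref{s.stab} we show that $G$ can be perturbed without changing the fixed points, and we deduce the main results.

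\section{Setting and main results}\label{s.setting}

\subsection{Periodic points and degree}
We regard $S^2$ both as the unit sphere of $\RR^3$ and as the Riemann sphere. We denote by $\#\Fix(f)$ the number, possibly infinite, of fixed points of $f$, counted \emph{without} multiplicity. We write $\|Df\|$ for the maximum of the norm of the derivative.

\begin{maintheorem}\label{th.main}
Let $f\colon S^2\to S^2$ be a $C^\infty$ map of degree $d$, with $|d|\ge2$. Then
\[
\liminf_{n\to\infty}\frac1n\log\#\Fix(f^n)\ge\log|d|.
\]
If $f$ is only $C^r$, for an integer $r\ge2$, this lower limit is at least $\log|d|-15\lambda/(r-1)$, where $\lambda=\lim_n\frac1n\log\|Df^n\|$.
\end{maintheorem}

On the other closed orientable surfaces, the Nielsen number $N(f)\le\#\Fix(f)$ controls the Lefschetz number $L(f)$. Indeed, $N(f)=|L(f)|$ on the torus \cite{BBPT75}, and $|L(f)-\chi|\le N(f)-\chi$ if the Euler characteristic $\chi$ is negative \cite{J98}. Hence we obtain the following.

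\begin{maincorollary}
Every $C^\infty$ map $f$ of a closed connected orientable surface satisfies
\[
\limsup_{n\to\infty}\frac1n\log^+\#\Fix(f^n)\ge\limsup_{n\to\infty}\frac1n\log^+|L(f^n)|.
\]
\end{maincorollary}

\subsection{Compositions}
Theorem~\ref{th.main} is a consequence of an estimate for the composition of one fixed map with an arbitrary one.

\begin{maintheorem}\label{th.comp}
Let $r\ge2$ be an integer and let $G\colon S^2\to S^2$ be a $C^r$ map with $|\deg G|\ge3$. There is $C>0$ such that every $C^1$ map $\psi\colon S^2\to S^2$ satisfies
\[
|\deg\psi|\le C\,(1+\|D\psi\|)^{15/(r-1)}\,\bigl(1+\#\Fix(\psi\circ G)\bigr).
\]
\end{maintheorem}

To deduce Theorem~\ref{th.main}, take $G=f^2$ and $\psi=f^{n-2}$, and observe that $\#\Fix(f^n)\ge1$ because $1+d^n\ne0$. This gives the $C^r$ statement, and we let $r\to\infty$ for the other one. The same argument applies to every realization of a random perturbation.

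\begin{maincorollary}
Let $f_1,f_2,\dots$ be $C^\infty$ maps of $S^2$ with $|\deg f_j|\ge2$ and $\sup_j\|Df_j\|<\infty$. Then $F_n=f_n\circ\dots\circ f_1$ has at least $e^{-o(n)}|\deg F_n|$ fixed points.
\end{maincorollary}

\subsection{Analytic maps and branched coverings}
The subexponential loss disappears when the singularities of $f$ are tame. By a \emph{branched covering} we mean a map which, in suitable topological charts around each point and its image, has the form $z\mapsto z^j$ with $j\ge1$.

\begin{maintheorem}\label{th.tame}
Let $f\colon S^2\to S^2$ have degree $d$, with $|d|\ge2$.
\begin{enumerate}
\item If $f$ is real analytic, then $\liminf_n|d|^{-n}\#\Fix(f^n)>0$.
\item If $f$ is a $C^1$ branched covering, then $\liminf_n|d|^{-n}\#\Fix(f^n)\ge1$.
\end{enumerate}
\end{maintheorem}

The maps $z\mapsto z^d$ show that the constant in the second item is optimal. The example $2z^2/|z|$ shows that differentiability cannot be dropped.

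\section{Rotation along loops of configurations}\label{s.rot}

Fix $q\ge3$. Let $\cC_q$ be the space of \emph{configurations} $c=(y,X)$, where $X\subset S^2$ has exactly $q$ points and $y\in S^2\setminus X$. Let $E\to\cC_q$ be the oriented circle bundle whose fibre over $(y,X)$ is the circle of tangent directions at $y$.

\subsection{The circle at infinity}
A \emph{flat structure} on an oriented circle bundle is an atlas of trivializations whose transition maps are locally constant with values in $\operatorname{Homeo}^+(S^1)$. It defines a parallel transport, which depends only on the homotopy class of the path. The next fact is classical, see \cite{Mo88}; we include the argument.

\begin{Lemma}\label{le.flat}
The bundle $E$ has a flat structure with the following property. Suppose that $X$ stays fixed while $y$ moves along a path, and lift the path to the universal cover of the hyperbolic surface $S^2\setminus X$. Then the directions of the geodesic rays towards any given point at infinity form a parallel field.
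\end{Lemma}

\begin{proof}
Fix $c_0=(y_0,X_0)$ and a holomorphic chart around $y_0$. For $c=(y,X)$ in a small neighbourhood of $c_0$, let $\pi_c\colon\DD\to S^2\setminus X$ be the holomorphic universal covering with $\pi_c(0)=y$ and $\pi_c'(0)>0$ in the chart. Its derivative at $0$ identifies $\partial\DD$ with the fibre $E_c$. Choose diffeomorphisms $h_c$ of $S^2$ sending $c_0$ to $c$, depending continuously on $c$ in the $C^1$ topology, with $h_{c_0}=\mathrm{id}$. We take them to be translations, in the chart, on a fixed neighbourhood of $y_0$. Let $H_c\colon\DD\to\DD$ be defined by $\pi_c\circ H_c=h_c\circ\pi_{c_0}$ and $H_c(0)=0$. It is quasiconformal, and so it extends to a homeomorphism of $\overline\DD$.

If $c_j\to c$, the dilatation of $H_{c_j}\circ H_c^{-1}$ tends to $1$. By Mori's theorem \cite{A66} these maps are equicontinuous on $\overline\DD$, and their limits are rotations. They are holomorphic on a fixed neighbourhood of $0$, with positive derivative at $0$, so the only limit is the identity. Hence $(c,\xi)\mapsto H_c(\xi)$, for $\xi\in\partial\DD$, is a continuous local trivialization of $E$.

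The transition map between two such trivializations is the boundary value of a lift of a diffeomorphism between two fixed pointed surfaces, and this diffeomorphism depends continuously on $c$. The induced isomorphism of deck groups is therefore locally constant. It determines the boundary map, because attracting fixed points of deck transformations are dense in $\partial\DD$. Thus the atlas is flat.

Finally, if $X=X_0$ along a path starting at $c_0$, the maps $h_c$ form an isotopy of $S^2\setminus X_0$. Its lift starting at the identity commutes with the deck group, so it fixes the circle at infinity. This gives the last assertion.
\end{proof}

\subsection{Rotation numbers}
Consider the group of increasing homeomorphisms of $\RR$ commuting with $t\mapsto t+1$. The translation number $\tau(T)=\lim_nT^n(0)/n$ is invariant under conjugacy and satisfies
\begin{equation}\label{eq.defect}
\tau(T^m)=m\,\tau(T)\quad(m\in\mathbb Z),\qquad|\tau(TT')-\tau(T)-\tau(T')|\le1;
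\end{equation}
see \cite{G01}. In particular, $|\tau|\le1$ on commutators.

Choose a point $\infty\in S^2$ and identify its complement conformally with $\CC$. Directions at points of $\CC$ are measured by their argument divided by $2\pi$. Let $\gamma$ be a loop in $\cC_q$ along which $y\ne\infty$. Following arguments continuously under parallel transport along $\gamma$, we get an element $T_\gamma$ of the group above. We set
\[
\rot(\gamma)=\tau(T_\gamma).
\]
This number is invariant under free homotopies in which $y\neq\infty$. If some parallel field closes up along $\gamma$, then $\rot(\gamma)$ is the number of turns it makes. If $y$ is constant along $\gamma$, then $\rot(\gamma)$ does not depend on the coordinate.

\begin{Lemma}\label{le.circle}
Let $X\subset\CC$ be fixed, and let $y$ go once counterclockwise around a circle which misses $X$ and encloses exactly $j$ of its points. The rotation number of this loop is
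\[
\kappa(j)=\begin{cases}0,& j=0,\\ 1,&0<j<q,\\ 2,&j=q.\end{cases}
\]
\end{Lemma}

\begin{proof}
If $j=0$, the loop is contractible with $y\ne\infty$. If $j=q$, the disc outside the circle, including $\infty$, misses $X$. A parallel field then extends continuously over this disc, and by the Poincar\'e--Hopf theorem it makes two turns along the circle.

If $0<j<q$, the circle is not null-homotopic in $S^2\setminus X$. It is smoothly isotopic there to a simple closed geodesic or to a horocycle around a cusp. Take a fixed point at infinity of the corresponding deck transformation. The directions towards it define a closed parallel field along each curve of the isotopy. The number of turns of this field relative to the tangent of the curve is an integer which varies continuously. It vanishes for the geodesic or the horocycle, where the angle is constant. The tangent of the original circle makes one turn, and so does the field.
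\end{proof}

\subsection{The Milnor--Wood inequality}
Let $b(Z)$ denote the sum of the Betti numbers of a space $Z$.

\begin{Proposition}\label{pr.MW}
Let $Z$ be a closed oriented surface, not necessarily connected, and let $y\colon Z\to S^2$ be continuous. Let $\Delta_1,\dots,\Delta_M\subset Z$ be disjoint closed discs with $y(\Delta_j)\subset\CC$, and let $Z^\circ$ be the complement of their interiors. Suppose that $(y,X)\colon Z^\circ\to\cC_q$ is continuous, and let $\gamma_j$ be its restriction to the oriented boundary of $\Delta_j$. Then
\[
\Bigl|\,2\deg y-\sum_{j=1}^M\rot(\gamma_j)\Bigr|\le b(Z)+M.
\]
\end{Proposition}

\begin{proof}
We may assume that $Z$ is connected, of genus $g$, so that $b(Z)=2g+2$. If $M=0$ and $y$ is not constant, we add a small disc, whose rotation number is zero. It is thus enough to prove the bound $2g+M$ when $M\ge1$.

The pull-back under $y$ of the bundle of directions of $S^2$ has Euler number $2\deg y$. It has a section over $Z^\circ$, because $Z^\circ$ retracts onto a graph. If this section makes $e_j$ turns along $\partial\Delta_j$, then $\sum_je_j=2\deg y$.

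Now measure angles from this section. Parallel transport gives a representation of $\pi_1(Z^\circ)$ by homeomorphisms of $\RR$ commuting with $t\mapsto t+1$, in which $\partial\Delta_j$ has translation number $\rot(\gamma_j)-e_j$. A product of conjugates of the $M$ boundary loops equals a product of $g$ commutators. By \eqref{eq.defect}, we get $|\sum_j(\rot(\gamma_j)-e_j)|\le M+2g$.
\end{proof}

\section{Large degree implies many returns}\label{s.count}

Throughout this section $G\colon S^2\to S^2$ is a $C^\infty$ map and $d$ denotes the degree of $G$. At a regular point $a$ we write $\epsilon(a)=\pm1$ for the sign of $\det DG(a)$.

\subsection{The random lift}
Given rotations $\rho=(\rho_1,\dots,\rho_q)\in\SO(3)^q$, set
\[
Z_\rho=\{(z_1,\dots,z_q)\in(S^2)^q:\ \rho_1^{-1}G(z_1)=\dots=\rho_q^{-1}G(z_q)\},
\]
and let $\pi\colon Z_\rho\to S^2$ be the common value. We call $\rho$ \emph{transverse} if the product of the maps $\rho_i^{-1}\circ G$ is transverse to the diagonal $\{(w,\dots,w)\}\subset(S^2)^q$. Since $\SO(3)^q$ acts transitively on $(S^2)^q$, the parametric transversality theorem shows that almost every $\rho$ is transverse. In that case $Z_\rho$ is a closed surface, which we endow with the preimage orientation. At a point where all the $z_i$ are regular, $\pi$ is a local diffeomorphism of sign $\epsilon(z_1)\cdots\epsilon(z_q)$. Therefore
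\begin{equation}\label{eq.degpi}
\deg\pi=d^q.
\end{equation}

\begin{Definition}
The \emph{complexity} $K(G)$ is the supremum, possibly infinite, of the numbers $(\#G^{-1}(w))^5$, for regular values $w$, and $b(Z_\rho)$, for transverse $\rho$ with $q\in\{3,5\}$.
\end{Definition}

Note that $K(G\circ\sigma)=K(G)$ for every rotation $\sigma$. The rest of this section proves the inequality announced in \eqref{eq.RSH}.

\begin{Proposition}\label{pr.count}
There is an absolute constant $C_0$ with the following property. Assume that $|d|\ge3$. Let $\psi\colon S^2\to S^2$ be a continuous map such that $P=\Fix(\psi\circ G)$ is finite and $G(P)$ consists of regular values of $G$. Then
\[
|\deg\psi|\le C_0\,K(G)\,(1+\#P).
\]
\end{Proposition}

\subsection{The auxiliary discs}\label{ss.discs}
Let $k=\deg\psi$. Observe that $G$ is injective on $P$, and that
\begin{equation}\label{eq.GP}
G(\psi(w))=w\iff w\in G(P).
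\end{equation}
By Sard's theorem there are two antipodal regular values outside $G(P)$. We call them the \emph{poles}, and we let $W$ be the union of $G(P)$ and the poles. We choose $\infty$ outside the finite set $G^{-1}(W)\cup\psi(W)$.

For each $v\in W$, take pairwise disjoint open discs $B_a\subset\CC$ centred at the points $a\in G^{-1}(v)\cup\{\psi(v)\}$. Let $\frac14B_a$ be the concentric disc with a quarter of the radius. Then take pairwise disjoint closed round discs $U_v$, centred at the points $v\in W$, so small that:
\begin{enumerate}
\item[(a)] over an open neighbourhood $U_v'$ of $U_v$ the map $G$ is a trivial covering, with inverse branches $s_a\colon U'_v\to\frac14B_a$, for $a\in G^{-1}(v)$;
\item[(b)] $\psi(U_v)\subset\frac14B_{\psi(v)}$.
\end{enumerate}
Let $\Sigma$ be the complement in $S^2$ of the interiors of the discs $U_v$.

If $p\in P$ and $v=G(p)$, then by \eqref{eq.GP} the function $\psi-s_p$ vanishes in $U_v$ only at $v$. Let $m_p$ be its winding number along $\partial U_v$. Near $p$ we have $\psi(G(z))-z=(\psi-s_p)(G(z))$, so the fixed point index of $p$ is $\epsilon(p)m_p$. The Lefschetz formula gives
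\begin{equation}\label{eq.lef}
\sum_{p\in P}\epsilon(p)\,m_p=kd+1.
\end{equation}

\begin{Lemma}\label{le.loops}
There is an absolute constant $C_1$ such that, for $q\in\{3,5\}$, some transverse $\rho\in\SO(3)^q$ has the following properties.
\begin{enumerate}
\item $\rho_i(U_v)\subset U_v'$ for all $i$ and $v$, and for every $w\in\Sigma$ the points $G(\psi(w)),\rho_1w,\dots,\rho_qw$ are pairwise distinct.
\item For $v\in W$ and $\mathbf a=(a_1,\dots,a_q)\in G^{-1}(v)^q$, consider the loop in $\cC_q$
\[
\gamma_{v,\mathbf a}(w)=\bigl(\psi(w),\{s_{a_1}(\rho_1w),\dots,s_{a_q}(\rho_qw)\}\bigr),\qquad w\in\partial U_v.
\]
If $v=G(p)$ with $p\in P$, then $\rot(\gamma_{v,\mathbf a})=m_p\,\kappa(\#\{i:a_i=p\})$. If $v$ is a pole, then $|\rot(\gamma_{v,\mathbf a})|\le C_1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The first item ensures that the $q+1$ points of $\gamma_{v,\mathbf a}(w)$ have distinct images under $G$, so the loops do lie in $\cC_q$. That item is an open condition on $\rho$, and a small change of $\rho$ changes the loops by a homotopy. Hence it is enough to find some $\rho$, transverse or not, with both properties.

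Let $\rho_i$ be the rotation of angle $i\theta$ about the axis through the poles, where $\theta>0$ is small. By \eqref{eq.GP}, $\dist(G(\psi(w)),w)$ is bounded away from zero on $\Sigma$. Also, the points $\rho_iw$ are distinct unless $w$ is a pole. This gives the first item.

Assume that $v=G(p)$, and let $\delta>0$ be the minimum of $|\psi-s_p|$ on $\partial U_v$. For small $\theta$ we have $|s_p\circ\rho_i-s_p|<\delta/2$ on $U_v$. Given $w\in\partial U_v$, let $w_t$ move radially from $w_0=w$ to $w_1=v$, and put
\[
y_t=\psi(w)-s_p(w)+s_p(w_t),\qquad x_{i,t}=s_{a_i}(\rho_iw_t).
\]
The points $x_{i,t}$ are distinct, because $U_v$ contains no pole. By (a) and (b) we have $y_t\in B_p$, and so $y_t\ne x_{i,t}$ when $a_i\ne p$. When $a_i=p$, we have $|y_t-x_{i,t}|>\delta/2$. Thus we have a homotopy of loops in $\cC_q$. At $t=1$ the points $x_{i,1}$ are constant, and $y_1$ winds $m_p$ times around the annulus $\{z\in B_p:|z-p|>\delta/2\}$. This annulus contains no $x_{i,1}$, and it surrounds exactly those with $a_i=p$. The formula follows from Lemma~\ref{le.circle} and \eqref{eq.defect}.

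Assume now that $v$ is a pole. Then $\psi(v)\notin G^{-1}(v)$, and we may contract $\psi|_{\partial U_v}$ to a constant inside $B_{\psi(v)}$. Take a conformal coordinate $u$ in which $U_v$ is the closed unit disc and $\rho_iu=\lambda_iu$, with the $\lambda_i$ distinct. Each smooth embedding $s_a\colon U_v\to B_a$ is isotopic, through embeddings in $B_a$, to $u\mapsto a+\beta u$ or to $u\mapsto a+\beta\bar u$, according to the sign $\epsilon(a)$, with $\beta>0$ as small as we wish. So the loop is homotopic to one in which $y=\psi(v)$ and the $i$th point is $a_i+\beta\lambda_iu$ or $a_i+\beta\overline{\lambda_iu}$, with $|u|=1$. Spaces of ordered tuples of distinct points in the plane are connected. Taking $\beta$ small, we may therefore move $(\lambda_1,\dots,\lambda_q)$ to $(1,\dots,q)$, and move $\psi(v)$ and the distinct centres $a_i$ to standard positions. The resulting homotopy class depends only on which of the $a_i$ coincide and on their signs. Since $q\le5$, there are finitely many possibilities, independent of $G$ and $\psi$.
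\end{proof}

\subsection{Counting the returns}
We can now prove Proposition~\ref{pr.count}, assuming as we may that $K(G)<\infty$. Let $q\in\{3,5\}$ and let $\rho$ be given by Lemma~\ref{le.loops}. On $Z_\rho$ define
\[
y=\psi\circ\pi,\qquad X=\{z_1,\dots,z_q\}.
\]
By \eqref{eq.degpi}, $\deg y=kd^q$. Over a point $w\in\Sigma$, the points $y,z_1,\dots,z_q$ have the distinct images $G(\psi(w)),\rho_1w,\dots,\rho_qw$ under $G$. Hence $(y,X)$ maps $\pi^{-1}(\Sigma)$ into $\cC_q$.

The set $\pi^{-1}(U_v)$ is a disjoint union of discs, one for each $\mathbf a\in G^{-1}(v)^q$. The disc indexed by $\mathbf a$ is mapped by $\pi$ diffeomorphically onto $U_v$, with sign $\epsilon(\mathbf a)=\epsilon(a_1)\cdots\epsilon(a_q)$. So its oriented boundary has rotation number $\epsilon(\mathbf a)\rot(\gamma_{v,\mathbf a})$. There are at most $(\#P+2)K(G)$ discs altogether, and at most $2K(G)$ of them lie over the poles.

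Let $v=G(p)$ with $p\in P$. The sum of $\epsilon(\mathbf a)$ over all $\mathbf a\in G^{-1}(v)^q$ is $d^q$. The sum over those $\mathbf a$ with no entry equal to $p$ is $(d-\epsilon(p))^q$, and the term of $\mathbf a=(p,\dots,p)$ is $\epsilon(p)^q$. Consequently,
\[
\sum_{\mathbf a}\epsilon(\mathbf a)\,\kappa(\#\{i:a_i=p\})=Q_q(\epsilon(p)),
\quad\text{where}\quad Q_q(t)=d^q-(d-t)^q+t^q.
\]
Set
\[
E_q=2kd^q-\sum_{p\in P}m_p\,Q_q(\epsilon(p)).
\]
Proposition~\ref{pr.MW} and Lemma~\ref{le.loops} yield
\begin{equation}\label{eq.Eq}
|E_q|\le(\#P+3+2C_1)\,K(G),\qquad q=3,5.
\end{equation}

It remains to eliminate the unknown integers $m_p$. For $\epsilon=\pm1$ we have
\[
Q_3(\epsilon)=(3d^2+2)\,\epsilon-3d,\qquad
Q_5(\epsilon)=(5d^4+10d^2+2)\,\epsilon-5d(2d^2+1),
\]
and so
\[
3Q_5(\epsilon)-5(2d^2+1)Q_3(\epsilon)=-(15d^4+5d^2+4)\,\epsilon.
\]
Using \eqref{eq.lef}, we obtain
\begin{align*}
3E_5-5(2d^2+1)E_3&=-kd\,(14d^4+10d^2)+(15d^4+5d^2+4)(kd+1)\\
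&=kd\,(d^2-1)(d^2-4)+15d^4+5d^2+4.
\end{align*}
Since $|d|\ge3$, we have $(d^2-1)(d^2-4)\ge d^4/3$. Hence $|k|$ is at most an absolute constant times $|E_3|+|E_5|+1$. Together with \eqref{eq.Eq} and $K(G)\ge1$, this proves Proposition~\ref{pr.count}.\qed

\section{Stability of the fixed points}\label{s.stab}

To apply Proposition~\ref{pr.count} we must replace $G$ by a map of controlled complexity, for which the fixed points lie over regular values. A perturbation could split a degenerate fixed point into many. We avoid this by changing $\psi$ at the same time.

\subsection{Perturbing one factor}
We measure $C^1$ distances by viewing maps into $S^2$ as maps into $\RR^3$. The next lemma is the only place where the differentiability of $\psi$ is used.

\begin{Lemma}\label{le.stab}
For each $C^1$ map $G\colon S^2\to S^2$ there is $\delta_G>0$ with the following property. If $\psi,G'\colon S^2\to S^2$ are $C^1$ maps and
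\[
\|G'-G\|_{C^1}<\frac{\delta_G}{1+\|D\psi\|},
\]
then $\deg G'=\deg G$, and there is a $C^1$ map $\psi'$ with $\deg\psi'=\deg\psi$ and
\[
\Fix(\psi'\circ G')=\Fix(\psi\circ G).
\]
\end{Lemma}

\begin{proof}
We take $\delta_G\le1$, so that $G$ and $G'$ are homotopic. For unit vectors $a\ne-b$, let $\Omega(a,b)\in\SO(3)$ be the rotation of least angle sending $a$ to $b$. The map $\Omega$ is smooth and $\Omega(a,a)=\mathrm{id}$. Put $A(z)=\Omega(G(z),G'(z))$. Comparing with the constant map $\Omega(G(z),G(z))$, we get
\[
\|DA\|\le C(1+\|DG\|)\,\|G'-G\|_{C^1}
\]
for an absolute constant $C$. We choose $\delta_G$ so that $\|DA\|\,\|D\psi\|\le1/2$.

Define $\phi\colon S^2\to S^2$ by $\phi(w)=A(\psi(w))\,w$. For every tangent vector $\xi$ we have
\[
|D\phi(w)\xi|\ge|\xi|-\|DA\|\,\|D\psi\|\,|\xi|\ge|\xi|/2.
\]
So $\phi$ is a local diffeomorphism of the sphere, and hence a diffeomorphism. It has degree one, since $\phi(w)\neq-w$ for all $w$. Let $\psi'=\psi\circ\phi^{-1}$.

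A point $z$ is fixed by $\psi'\circ G'$ if and only if there is $w$ with $\psi(w)=z$ and $\phi(w)=G'(z)$. Given the first equation, the second reads $A(z)w=G'(z)$, that is, $w=G(z)$. So the condition is equivalent to $\psi(G(z))=z$.
\end{proof}

\begin{Proposition}\label{pr.analytic}
Let $G$ and $\psi$ be $C^1$ maps of $S^2$, with $|\deg G|\ge3$. If $G_0$ is a real analytic map of $S^2$ with $\|G_0-G\|_{C^1}<\delta_G/(1+\|D\psi\|)$, then
\[
|\deg\psi|\le C_0\,K(G_0)\,\bigl(1+\#\Fix(\psi\circ G)\bigr).
\]
\end{Proposition}

\begin{proof}
We may assume that $P=\Fix(\psi\circ G)$ is finite. The Jacobian of $G_0$ is analytic and not identically zero, so the critical set has zero area. By Sard's theorem, and since $G_0$ is a local diffeomorphism elsewhere, the preimage of the set of critical values also has zero area. Hence, for almost every rotation $\sigma$, the map $G'=G_0\circ\sigma$ sends $P$ to regular values. For such a $\sigma$ close enough to the identity, Lemma~\ref{le.stab} applies to $G'$. We conclude by Proposition~\ref{pr.count} for $G'$ and $\psi'$.
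\end{proof}

\subsection{Smooth maps}
We use two classical results. The first is Jackson's theorem on simultaneous approximation \cite{BBL02}: a compactly supported $C^r$ function on $\RR^3$ can be approximated on a given compact set, together with its first derivatives, by polynomials of degree at most $\ell$ with error $O(\ell^{1-r})$. The second is Milnor's bound \cite{M64}: the zero set in $\RR^m$ of polynomials of degree at most $\ell$ has sum of Betti numbers at most $\ell(2\ell-1)^{m-1}$.

\begin{proof}[Proof of Theorem~\ref{th.comp}]
Extend $G$ to a compactly supported $C^r$ map of $\RR^3$, and let $F_\ell\colon\RR^3\to\RR^3$ be polynomial approximations as above. For large $\ell$, the map $F_\ell$ has no zeros on $S^2$, and $G_\ell=F_\ell/|F_\ell|$ is a real analytic map of $S^2$ with $\|G_\ell-G\|_{C^1}=O(\ell^{1-r})$.

Let us estimate $K(G_\ell)$. The equations
\[
|z_i|^2=1,\qquad \rho_1^{-1}F_\ell(z_1)\times\rho_i^{-1}F_\ell(z_i)=0\qquad(1\le i\le q)
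\]
have degree at most $2\ell$ on $\RR^{3q}$. They say that $\rho_i^{-1}G_\ell(z_i)=\pm\rho_1^{-1}G_\ell(z_1)$, and the signs are locally constant on the set of solutions. Thus $Z_\rho$ is open and closed in that set, and $b(Z_\rho)\le(4\ell)^{15}$ for $q\le5$. In the same way, the equations $|z|^2=1$ and $F_\ell(z)\times w=0$ show that a regular value $w$ has at most $(2\ell)^3$ preimages. Therefore
\[
K(G_\ell)\le(4\ell)^{15}.
\]
Given $\psi$, we can apply Proposition~\ref{pr.analytic} to $G_0=G_\ell$ for some $\ell\le C'(1+\|D\psi\|)^{1/(r-1)}$, where $C'$ depends only on $G$ and $r$. This gives the desired inequality.
\end{proof}

As explained in Section~\ref{s.setting}, this also completes the proof of Theorem~\ref{th.main}.

\subsection{Maps with tame singularities}

\begin{proof}[Proof of Theorem~\ref{th.tame}]
(1) Let $G=f^2$. The sets $Z_\rho$, for $\rho\in\SO(3)^q$, and $G^{-1}(w)$, for $w\in S^2$, are the fibres of projections of compact real analytic sets. Such a family has finitely many homeomorphism types, by the triviality theorem for globally subanalytic sets \cite{DM96}. Hence $K(G)<\infty$, and we apply Proposition~\ref{pr.analytic} with $G_0=G$ and $\psi=f^{n-2}$.

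(2) Fix $m\ge2$, and let $G=f^m$ and $q=|d|^m$. By uniformization, $G=G_0\circ h$, where $h$ is a homeomorphism and $G_0$ is a rational map of degree $q$. Let $V$ be the finite set of critical values of $G_0$. Take $n>m$ with $\Fix(f^n)$ finite. There are rotations $\sigma$ arbitrarily close to the identity such that $G\circ\sigma$ sends $\Fix(f^n)$ outside $V$. Apply Lemma~\ref{le.stab} to $G'=G\circ\sigma$ and $\psi=f^{n-m}$, and put $\psi_0=h\circ\sigma\circ\psi'$. Then $\psi_0\circ G_0$ is conjugate to $\psi'\circ G'$ by $h\circ\sigma$. Its set $P$ of fixed points satisfies
\[
\#P=\#\Fix(f^n),\qquad G_0(P)\cap V=\emptyset,
\]
and $k=\deg\psi_0$ satisfies $|k|=|d|^{n-m}$.

No lift is needed now. We apply Proposition~\ref{pr.MW} to $Z=S^2$ and $w\mapsto(\psi_0(w),G_0^{-1}(w))$, removing small discs around the points of $W=G_0(P)\cup V$, with $\infty\notin G_0^{-1}(W)\cup\psi_0(W)$. Define $m_p$ as in Subsection~\ref{ss.discs}. The first homotopy in the proof of Lemma~\ref{le.loops}, with every $\rho_i$ the identity and the $a_i$ distinct, shows that the loop around $G_0(p)$ has rotation number $m_p\kappa(1)=m_p$. All signs $\epsilon(p)$ are positive, so these numbers add up to $kq+1$ by \eqref{eq.lef}.

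For $v\in V$ we have $\psi_0(v)\notin G_0^{-1}(v)$, and the loop around $v$ is homotopic to $(y_0,G_0^{-1}(w))$ with $y_0=\psi_0(v)$ constant. The rotation number of this loop is independent of the coordinate. It does not change when we shrink the circle around $v$ and move $y_0$ in the connected set $S^2\setminus G_0^{-1}(v)$. So it depends only on $G_0$ and $v$. We conclude that $|2k-kq-1|\le\#P+C_m$, with $C_m$ independent of $n$. Hence
\[
\#\Fix(f^n)\ge(1-2|d|^{-m})\,|d|^n-C_m-1.
\]
This holds trivially when $\Fix(f^n)$ is infinite. Letting $n\to\infty$ and then $m\to\infty$ finishes the proof.
\end{proof}

\end{document}
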